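\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,framed,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Op}{\mathsf{Op}}
\newcommand{\Sy}{\mathcal S}
\newcommand{\To}{\mathcal T}
\newcommand{\pa}{\partial}
\newcommand{\om}{\omega}
\newcommand{\ho}{\widehat\omega}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\arccosh}{arccosh}

\title{Quantum KdV hierarchy and the Bohr--Sommerfeld rule}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the correspondence principle for the quantum Korteweg--de Vries (KdV) hierarchy of Buryak and Rossi. Its eigenvectors are labelled by partitions. As $\hbar\to0$, the eigenvalue attached to a partition with $r_j$ parts equal to $j$ approaches the classical KdV Hamiltonian at the actions $\hbar r_j$, uniformly over all states of bounded energy. The eigenvector equidistributes on the corresponding invariant torus, which may have infinitely many open gaps. The two main tools are an explicit quantization of Hill's discriminant which commutes with the hierarchy, and a general criterion for the Bohr--Sommerfeld rule. The criterion also applies to the transfer matrix of Bazhanov, Lukyanov and Zamolodchikov at large central charge.
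\end{abstract}

\section{Introduction}

\subsection{Symbols and operators.}
Let $\Lambda:=\C[p_1,p_2,\dots]=\bigoplus_{n\ge0}\Lambda_n$, where $p_j$ has degree $j$. For a partition $\lambda$ with $r_j=r_j(\lambda)$ parts equal to $j$, put $|\lambda|:=\sum jr_j$ and $p_\lambda:=\prod p_j^{r_j}$. We use the Hermitian product for which the $p_\lambda$ are orthogonal and $\|p_\lambda\|^2=\prod j^{r_j}r_j!$. For $0<\hbar\le1$ and $j\ge1$, the operators
\[
\ho_j:=\sqrt\hbar\,p_j,\qquad \ho_{-j}:=\sqrt\hbar\,j\,\frac{\pa}{\pa p_j}
\]
are adjoint to each other. They quantize the Fourier coefficients of a real function $u=\sum_{j\ne0}\om_je^{ijx}$ on $\R/2\pi\Z$. We write $H^k_0$ for the Sobolev space of such functions, $L^2_0:=H^0_0$, and $\av f$ for the mean of $f$ over the circle. The Hamiltonian vector field of a function $G(u)$ is $X_G:=\pa_x\nabla G$, where $dG[v]=\av{v\nabla G}$.

A \emph{symbol} is a power series $G$ in the $\om_j$. We obtain $\Op_\hbar(G)$ by substituting $\ho_j$ for $\om_j$, with negative indices placed on the right. Its matrix elements are finite sums, and it preserves each $\Lambda_n$ if $G$ is invariant under translations of $x$.

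Put $\phi_j:=\om_j/(ij)$, so that $\phi:=\sum\phi_je^{ijx}$ is a primitive of $u$. Let $\Sy$ be the Fr\'echet algebra of symbols
\[
G=\sum_{m\ge0}\ \sum_{a\in(\Z\setminus0)^m}g(a)\,\phi_{a_1}\cdots\phi_{a_m},\qquad
\|G\|_\rho:=\sum_{m\ge0}\rho^m\sup_{a\in(\Z\setminus0)^m}|g(a)|<\infty\quad\text{for all }\rho>0,
\]
with $g$ symmetric. It contains the polynomials in finitely many $\om_j$, which we simply call polynomials, and it is stable under each $\pa/\pa\om_j$.

\subsection{Quantum Korteweg--de Vries hierarchy.}
Buryak and Rossi \cite{BR} used the Double Ramification cycle to construct commuting operators $G_k(\epsilon)$ on $\Lambda$ which quantize the KdV hierarchy with respect to its first Poisson structure. We follow the conventions of van Ittersum and Ruzza \cite{vIR1} and set the zero mode to zero; other values only produce linear combinations of the same operators. We trade the dispersion $\epsilon$ for a real coupling constant $\sigma$ and put
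\begin{equation}\label{eq:K}
K_k(\sigma):=(2k+1)!!\,(2\sigma)^k\,\hbar^{(k+2)/2}\,G_k\Bigl(-\frac{2}{\sigma\sqrt\hbar}\Bigr),\qquad k\ge0 .
\end{equation}
These operators are Hermitian and polynomial in $\sigma$. For example,
\begin{align*}
K_1&=\Op_\hbar\av{\tfrac12u_x^2+\sigma u^3}+\tfrac{\hbar}{240},\\
K_2&=\Op_\hbar\av{\tfrac12u_{xx}^2+5\sigma uu_x^2+\tfrac52\sigma^2u^4+\hbar\sigma^2\bigl(\tfrac52u_x^2-\tfrac54u^2\bigr)}-\tfrac{\hbar}{504}+\tfrac{7}{96}\hbar^2\sigma^2 .
\end{align*}
At $\hbar=0$ their symbols are the classical KdV Hamiltonians $H_k(u;\sigma)$ \cite{Bur}, with Lax operator $-\pa_x^2+\sigma u$.

Dubrovin \cite{Dub} diagonalized the hierarchy at $\epsilon=0$, and Ruzza and Yang \cite{RY} deformed his eigenvectors as power series in $\epsilon$. Van Ittersum and Ruzza proved that the generating series of traces are quasimodular \cite{vIR1}, and that the eigenvalues are shifted symmetric to first order in $\epsilon$ \cite{vIR2}. These results concern averages or expansions in the dispersion. Here we ask how an individual eigenvalue, and its eigenvector, are related to the KdV equation itself.

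By \cite[Appendix~A]{vIR1}, $K_k(0)$ acts on $p_\lambda$ as $\hbar\sum_i\lambda_i^{2k+1}$ plus a constant. So some real linear combination of the $K_k(0)$ has simple spectrum on $\Lambda_n$. By Rellich's theorem \cite[II.6]{Kato}, the same combination of the $K_k(\sigma)$ has an orthonormal eigenbasis which is analytic in $\sigma\in\R$. This basis diagonalizes all $K_k(\sigma)$ for small $\sigma$, hence for all $\sigma$. We obtain
\[
K_k(\sigma)\,\psi_\lambda(\sigma)=E_k(\lambda;\sigma)\,\psi_\lambda(\sigma),\qquad \psi_\lambda(\sigma)\in\Lambda_{|\lambda|},\qquad \psi_\lambda(0)=p_\lambda/\|p_\lambda\| .
\]

On the classical side, let $\Delta(z;q)$ be the trace of the monodromy of $-y''+qy=zy$ over one period, and let $\gamma_j(q)$, $j\ge1$, be the spectral gaps. The actions of Flaschka and McLaughlin \cite{FM} are
\begin{equation}\label{eq:J}
J_j(q):=\frac1{\pi^2}\int_{\gamma_j(q)}\arccosh\frac{|\Delta(z;q)|}2\,dz .
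\end{equation}
For $\sigma\ne0$ and a sequence $I_j\ge0$ with $\sum jI_j<\infty$, the set
\[
\To_\sigma(I):=\{u\in L^2_0 : J_j(\sigma u)=\sigma^2I_j\text{ for all }j\}
\]
is a compact torus, with one circle for each $I_j>0$ \cite{KP}. If $\sum j^{2k+1}I_j<\infty$, then $H_k(\,\cdot\,;\sigma)$ takes a constant value $\mathcal H_k(I;\sigma)$ on it. We say that unit vectors $\psi$ \emph{equidistribute} on a torus as $\hbar\to0$ if $(\psi,\Op_\hbar(Q)\psi)$ tends to the Haar average of $Q$ over that torus, for every polynomial $Q$.

\begin{framed}
\begin{theorem}\label{thm:main}
Fix $\sigma\in\R\setminus\{0\}$ and $R>0$.
\begin{enumerate}[\upshape(i)]
\item For every $k\ge1$,
\[
\lim_{\hbar\to0}\ \max\Bigl\{\,\bigl|E_k(\lambda;\sigma)-\mathcal H_k(\hbar\, r(\lambda);\sigma)\bigr|\ :\ \hbar\sum\nolimits_i\lambda_i^{2k+1}\le R\,\Bigr\}=0 .
\]
\item Let $\hbar\to0$ along a sequence, and let $\lambda=\lambda(\hbar)$ satisfy
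\begin{equation}\label{eq:seq}
\hbar|\lambda|\le R,\qquad \hbar\,r_j(\lambda)\to I_j\quad\text{for every }j\ge1 .
\end{equation}
Then the eigenvectors $\psi_\lambda(\sigma)$ equidistribute on $\To_\sigma(I)$.
\end{enumerate}
\end{theorem}
\end{framed}

Thus the multiplicities of a partition are the quantized actions of KdV. Rectangular partitions correspond to cnoidal waves, and partitions with $g$ different part sizes to $g$-gap solutions. Every invariant torus in $L^2_0$ occurs in (ii), and neither $\sigma$ nor $R$ has to be small. In the variables of \cite{vIR1}, the theorem describes the spectrum on $\Lambda_n$ for $n\to\infty$ with $\epsilon$ of order $\sqrt n$. The rule is not exact at finite $\hbar$ (see Appendix~\ref{app}), and our proof gives no rate of convergence.

For finitely many degrees of freedom, rules of this kind go back to Colin de Verdi\`ere \cite{CdV}. The closest result in field theory is that of Moll \cite{Moll} for the Benjamin--Ono equation, where the quantum spectrum is known in closed form and the rule is exact. For KdV with its second Poisson structure, the rule has been used at a physical level of rigour by Smirnov \cite{Smi} and by Dymarsky, Kakkar, Pavlenko and Sugishita \cite{DKPS}. We know of no earlier proof for either structure.

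\subsection{Quantum Hill discriminant.}
On a general torus in $L^2_0$ the higher Hamiltonians are infinite, so they cannot be used to locate an eigenvector. We use a quantization of $\Delta$ instead. Hill's equation with potential $u$ is equivalent to $Y'=A(\phi)Y$, where $Y=(y'-\phi y,\,y)^t$ and
\[
A(\phi):=\begin{pmatrix}-\phi&-z-\phi^2\\ 1&\phi\end{pmatrix}.
\]
With $C(x):=-\log|2\sin(x/2)|$, define
\begin{equation}\label{eq:W}
W(z;u,s):=\sum_{n\ge0}\ \int\limits_{0<x_1<\dots<x_n<2\pi}\!\!\exp\Bigl(s\sum_{i<l}C(x_i-x_l)\,\pa_{y_i}\pa_{y_l}\Bigr)\tr\bigl(A(y_n)\cdots A(y_1)\bigr)\Big|_{y_i=\phi(x_i)}dx .
\end{equation}
At $s=0$ this is the Dyson series of $\Delta(z;u)$. Put
\begin{equation}\label{eq:T}
T(z;\sigma):=\Op_\hbar\,W(z;\sigma u,\hbar\sigma^2).
\end{equation}

\begin{framed}
\begin{theorem}\label{thm:T}
The series \eqref{eq:W} converges in $\Sy$ to a translation invariant symbol which is entire in $(z,s)$. Every $\psi_\lambda(\sigma)$ is an eigenvector of $T(z;\sigma)$ for all $z\in\C$. In particular, the operators $T(z;\sigma)$ commute with each other and with the quantum KdV hierarchy.
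\end{theorem}
\end{framed}

We obtain $T$ as a limit of the transfer matrix of Bazhanov, Lukyanov and Zamolodchikov \cite{BLZ1}, by a quantum version of the Gardner transformation \cite{MGK}.

\subsection{A criterion for the Bohr--Sommerfeld rule.}
Now let $W(z;u,s)\in\Sy$ be any translation invariant symbol which depends smoothly on $(z,s)\in\C\times[0,\infty)$ and holomorphically on $z$. Put $F(z;u):=W(z;u,0)$ and define $T$ by \eqref{eq:T}. Let $J_1,J_2,\dots$ be real analytic functions on $L^2_0$. Consider the following hypotheses.
\begin{enumerate}[(H1)]
\item The flows of the $X_{J_j}$ are real analytic and $2\pi$-periodic. Together they define a continuous action of $(\R/2\pi\Z)^\infty$ on $L^2_0$, whose orbits (\emph{tori}) are the level sets of $u\mapsto F(\,\cdot\,;u)$.
\item For each $j$, each open ball $\mathcal B\subset L^2_0$ and each $u_0\in\mathcal B$, there is a $C^1$ function $\Phi$, defined near $F(\,\cdot\,;u_0)$ in the disc algebra of some closed disc, such that $J_j(u)=\Phi(F(\,\cdot\,;u))$ for all $u\in\mathcal B$ for which the right side is defined.
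\item There are $z_j\in\C$ and $\kappa_j\ne0$ such that, up to $O(\|u\|^3)$,
\[
J_j(u)=|\om_j|^2/j,\qquad F(z_j;u)=F(z_j;0)+\kappa_j|\om_j|^2/j .
\]
\item For each $\hbar$, the $T(z;\sigma)$ have a common orthonormal eigenbasis $\psi_\lambda(\sigma)\in\Lambda_{|\lambda|}$ which is $C^1$ in $\sigma\in\R$, with $\psi_\lambda(0)=p_\lambda/\|p_\lambda\|$.
\end{enumerate}

\begin{framed}
\begin{theorem}\label{thm:crit}
Assume {\upshape(H1)--(H4)} and \eqref{eq:seq}, and let $\sigma\ne0$. Every subsequence has a further subsequence for which there is a torus $\To$ with
\[
J_j|_{\To}=\sigma^2I_j\qquad\text{for all }j\ge1,
\]
such that $\psi_\lambda(\sigma)$ equidistributes on $\sigma^{-1}\To$ and the eigenvalue of $T(z;\sigma)$ on $\psi_\lambda(\sigma)$ converges to $F(z;\,\cdot\,)|_\To$, locally uniformly in $z$.
\end{theorem}
\end{framed}

The idea is Ehrenfest's principle that quantum numbers and classical actions are both adiabatic invariants. We follow an eigenvector from the free point $\sigma=0$ and show that the actions of the limiting torus, divided by $\sigma^2$, do not change. We differentiate eigenvalues only, so no lower bound on the spacing of the spectrum is needed.

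\paragraph{Large central charge.}
For $b,P>0$, the free field realization identifies $\Lambda$ with the Virasoro Verma module of central charge $c=13+3b^2+12b^{-2}$ and highest weight $\frac{c-1}{24}+2P^2b^{-2}$. The transfer matrix $T_P(z;b)$ of \cite{BLZ1}, recalled in \eqref{eq:WP}, acts on it. We label its eigenvectors $\psi_\lambda$ by continuation from $b=0$ at fixed $P$. For $u\in L^2_0$, put
\begin{equation}\label{eq:JP}
v:=P+\frac u2,\qquad q:=v_x+v^2,\qquad J^P_j(u):=\frac1{\pi^2}\int_{\gamma_j(q)}\arccosh\frac{|\Delta(z;q)|}{2}\,\frac{dz}z .
\end{equation}

\begin{theorem}\label{thm:BLZ}
Fix $P>0$ and assume \eqref{eq:seq} with $\hbar=b^2\sim12/c$. Every subsequence has a further subsequence along which the eigenvalue of $T_P(z;b)$ on $\psi_\lambda$ converges to $\Delta(z;q)$, for some $u$ with $J_j^P(u)=I_j$ for all $j$. Along it, $\psi_\lambda$ equidistributes on the torus of all $u$ with this discriminant.
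\end{theorem}

Subsequences remain here because we do not prove that the $J^P_j$ determine the torus.

\subsection*{Outline of the rest of the paper.}
Section~\ref{sec:crit} proves the criterion and Section~\ref{sec:T} proves Theorem~\ref{thm:T}. In Section~\ref{sec:appl} we deduce Theorems~\ref{thm:main} and~\ref{thm:BLZ}. Appendix~\ref{app} contains a perturbative computation used in Section~\ref{sec:T}.

\section{Symbols and invariant tori}\label{sec:crit}

\subsection{Limit measures}
The ball $\mathcal B_R:=\{u:\sum_{j>0}|\om_j|^2\le R\}$ is compact and metrizable in the weak topology. Call a unit vector \emph{$R$-bounded} if it lies in $\bigoplus_{\hbar n\le R}\Lambda_n$. Put
\[
D_k:=\sum_{j>0}j^{2k}\,\ho_j\ho_{-j},\qquad \psi_a:=\ho_{-a_1}\cdots\ho_{-a_m}\psi\quad(a\in\Z_{>0}^m).
\]
Since $D_0=\hbar n$ on $\Lambda_n$, every $R$-bounded $\psi$ satisfies
\begin{equation}\label{eq:ann}
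\sum_a\|\psi_a\|^2\le R^m,\qquad \sum_aa_1^{2k}\|\psi_a\|^2\le R^{m-1}(\psi,D_k\psi).
\end{equation}

\begin{lemma}\label{lem:bound}
Let $G\in\Sy$, let $\psi$ be $R$-bounded, and put $\rho=3\sqrt R$. Then $|(\psi,\Op_\hbar(G)\psi)|\le\|G\|_\rho$. If $G'$ is the part of $G$ of degree at most $N$ in the $\om_j$ with $|j|\le N$, then
\[
|(\psi,\Op_\hbar(G-G')\psi)|\le2N^{-1/2}\|G\|_{2\rho}.
\]
The same bounds hold for the values of $G$ and $G-G'$ on $\mathcal B_R$.
\end{lemma}

\begin{proof}
By \eqref{eq:ann} and Cauchy--Schwarz, $\sum_a\|\psi_a\|/(a_1\cdots a_m)\le(\zeta(2)R)^{m/2}$. Move the creation operators to the left slot of the scalar product and sum over the $2^m$ sign patterns of the indices. As $2\sqrt{\zeta(2)}<3$, the first bound follows. Requiring one of $m$ indices to exceed $N$ gains a factor $mN^{-1/2}\le2^mN^{-1/2}$, and the terms of degree $m>N$ contribute at most $2^{-N}\|G\|_{2\rho}$. For functions, replace $\|\psi_a\|$ by $|\om_{a_1}\cdots\om_{a_m}|$.
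\end{proof}

In particular, symbols in $\Sy$ are weakly continuous on balls. If $Q$ is a polynomial and $G\in\Sy$, Wick's theorem gives
\begin{equation}\label{eq:wick}
\Op_\hbar(Q)\Op_\hbar(G)=\Op_\hbar\bigl(QG+O(\hbar)\bigr),\qquad
\frac i\hbar\bigl[\Op_\hbar(Q),\Op_\hbar(G)\bigr]=\Op_\hbar\bigl(dG[X_Q]+O(\hbar)\bigr).
\end{equation}
The errors are finite sums of products of derivatives of $Q$ and $G$, so they are $O(\hbar)$ in $\Sy$. The next lemma is a simple case of the theory of Wigner measures \cite{AN}.

\begin{lemma}\label{lem:measure}
Any sequence of $R$-bounded vectors with $\hbar\to0$ has a subsequence along which $(\psi,\Op_\hbar(G)\psi)\to\int G\,d\mu$ for all $G\in\Sy$, where $\mu$ is a probability measure on $\mathcal B_R$.
\end{lemma}

\begin{proof}
Choose a subsequence along which the limit $L(Q)$ exists for all polynomials. The vector $\Op_\hbar(Q)\psi$ has components only in degrees $n$ with $\hbar n\le R+O(\hbar)$. So \eqref{eq:wick} gives
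\[
L(|Q|^2)\ge0,\qquad L\Bigl(|Q|^2\sum_{0<j\le N}|\om_j|^2\Bigr)\le R\,L(|Q|^2).
\]
The multiplications by the $\om_j$ are therefore commuting bounded normal operators on the Hilbert space defined by $L$. Let $\mu$ be their joint spectral measure in the vector $1$. Lemma~\ref{lem:bound} extends the convergence from polynomials to $\Sy$.
\end{proof}

We also need a form of the classical relation between period and action.

\begin{lemma}\label{lem:virial}
Under {\upshape(H1)} and {\upshape(H3)}, the Haar average of $dJ_j(q)[q]$ over a torus equals $2J_j$.
\end{lemma}

\begin{proof}
The form $\Omega(v,w):=\av{w\,\pa_x^{-1}v}$ is bounded and antisymmetric on $L^2_0$, and $dJ_j[w]=\Omega(X_{J_j},w)$. Let $q_t$ be the orbit of $X_{J_j}$ through $q$, and put
\[
a(q):=\int_0^{2\pi}dJ_j(q_t)[q_t]\,dt=\int_0^{2\pi}\Omega(\dot q_t,q_t)\,dt .
\]
All orbits are $2\pi$-periodic. Varying $q$ and integrating by parts therefore gives
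\[
\delta a=2\int_0^{2\pi}\Omega(\dot q_t,\delta q_t)\,dt=4\pi\,\delta J_j .
\]
Both $a$ and $J_j$ vanish at $0$, so $a=4\pi J_j$. Now average over the torus.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:crit}}
We treat $\sigma>0$; the other case is the same. Write $\psi=\psi_\lambda(\sigma)$, and let $t(z;\sigma)$ be the eigenvalue of $T(z;\sigma)$ on it. Since $T$ is diagonal in an orthonormal basis, we have the Hellmann--Feynman formula
\begin{equation}\label{eq:HF}
\pa_\sigma t=(\psi,(\pa_\sigma T)\psi).
\end{equation}
By Lemma~\ref{lem:bound}, $t$ and $\pa_\sigma t$ are locally bounded in $(z,\sigma)$, uniformly in $\hbar$. By Cauchy's estimates and the Arzel\`a--Ascoli theorem, we may pass to a subsequence along which $t$ converges locally uniformly to a function $\tau(z;\sigma)$.

\medskip\noindent\emph{Step 1: concentration on a torus.}
Fix $\sigma>0$. Let $\mu$ be a limit measure of $\psi$ along a further subsequence, and let $\nu$ be its image under $u\mapsto\sigma u$. The symbol of $T$ tends to $F(z;\sigma u)$ in $\Sy$. For a polynomial $Q$ we have $(\psi,\Op_\hbar(Q)T\psi)=t\,(\psi,\Op_\hbar(Q)\psi)$, so \eqref{eq:wick} gives
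\[
\int Q(u)\bigl(F(z;\sigma u)-\tau(z;\sigma)\bigr)\,d\mu=0 .
\]
Polynomials are dense in $C(\mathcal B_R)$. Hence $F(\,\cdot\,;q)=\tau(\,\cdot\,;\sigma)$ on the support of $\nu$. By (H1) this equation defines a torus $\To(\sigma)$. It is compact in norm, so the weak and the norm topology agree on it.

\medskip\noindent\emph{Step 2: equidistribution.}
Since $(\psi,[\Op_\hbar(Q),T]\psi)=0$, the second formula in \eqref{eq:wick} gives
\[
\int dF(z;q)[X_Q]\,d\nu=0\qquad\text{for all $z$ and all polynomials }Q.
\]
By (H2), on $\To(\sigma)$ the differential $dJ_j$ is obtained from $dF(\,\cdot\,;q)$ by applying one fixed continuous linear functional, namely $d\Phi$ at $\tau(\,\cdot\,;\sigma)$. Therefore
\[
\int dQ[X_{J_j}]\,d\nu=-\int dJ_j[X_Q]\,d\nu=0 .
\]
This extends from polynomials to every $C^1$ function $G$ on $L^2_0$. Indeed, let $\Pi_N$ be the projection on the modes $|j|\le N$. Then $G\circ\Pi_N$ is a $C^1$ limit of polynomials on bounded sets, and $dG(\Pi_Nq)[\Pi_NX_{J_j}]$ tends to $dG(q)[X_{J_j}]$ uniformly on the compact torus.

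Applying this to the composition of $G$ with the flow of $X_{J_j}$ shows that $\nu$ is invariant under that flow. These flows generate a dense subgroup of $(\R/2\pi\Z)^\infty$, so $\nu$ is the Haar measure $\nu_\sigma$ of $\To(\sigma)$. As it is determined by $\tau$, the further subsequence in Step~1 was unnecessary.

\medskip\noindent\emph{Step 3: adiabatic invariance.}
By \eqref{eq:HF}, Step~2 and dominated convergence,
\[
\tau(z;\sigma_2)-\tau(z;\sigma_1)=\int_{\sigma_1}^{\sigma_2}\frac{d\sigma}{\sigma}\int dF(z;q)[q]\,d\nu_\sigma(q),\qquad 0<\sigma_1<\sigma_2 .
\]
Let $J_j(\sigma)$ be the value of $J_j$ on $\To(\sigma)$. By (H2), locally in $\sigma$ it equals $\Phi(\tau(\,\cdot\,;\sigma))$. It is therefore locally Lipschitz. By the chain rule and Lemma~\ref{lem:virial}, for almost every $\sigma$,
\[
J_j'(\sigma)=\frac1\sigma\int dJ_j(q)[q]\,d\nu_\sigma=\frac2\sigma\,J_j(\sigma).
\]
So $J_j(\sigma)/\sigma^2$ is constant on $(0,\infty)$.

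\medskip\noindent\emph{Step 4: the constant.}
A translation invariant symbol has no linear term. Hence $T(z_j;\sigma)=F(z_j;0)+\sigma^2\widetilde T(\sigma)$, where the symbol of $\widetilde T$ is smooth in $(\sigma,\hbar)$. By (H3) this symbol equals $\kappa_j|\om_j|^2/j+O(\hbar)$ at $\sigma=0$. So the eigenvalue of $\widetilde T(0)$ on $p_\lambda$ is $\kappa_j\hbar r_j+O(\hbar)$. By \eqref{eq:HF} for $\widetilde T$, its eigenvalue is Lipschitz in $\sigma\in[0,1]$, uniformly in $\hbar$. Thus
\[
\tau(z_j;\sigma)=F(z_j;0)+\sigma^2\kappa_jI_j+O(\sigma^3).
\]
On the other hand $\To(\sigma)\subset\sigma\mathcal B_R$, so (H3) gives $\tau(z_j;\sigma)=F(z_j;0)+\kappa_jJ_j(\sigma)+O(\sigma^3)$. The constant in Step~3 is therefore $I_j$. \qed

\section{The quantum discriminant}\label{sec:T}

The operators $T$ and $K_k/\hbar$ depend on $(\sigma,\hbar)$ only through $\sigma\sqrt\hbar$, so in this section we take $\hbar=1$.

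\subsection{Convergence}
In each term of the trace in \eqref{eq:W}, the two off-diagonal entries of $A$ occur equally often. The trace is therefore a sum of at most $4^n$ monomials $\pm z^a\prod y_i^{d_i}$ with $d_i\le2$ and $2a+\sum d_i=n$. The exponential replaces such a monomial by a sum over partial matchings of its factors $y_i$, in which no two factors with the same index are matched. There are at most $2^n\sqrt{n!}$ such matchings. A matched pair contributes $sC(x_i-x_l)$. An unmatched factor contributes $\phi(x_i)$, and $\|\phi(x_i)\|_\rho=\rho$.

The matched pairs form a graph on $\{1,\dots,n\}$ with degrees at most two, that is, a union of paths and cycles. Since $|C|^4$ is square integrable, the integral of $\prod|C(x_i-x_l)|^4$ over $[0,2\pi]^n$ is at most $M^n$ for a constant $M$. By H\"older's inequality, the integral of $\prod|C(x_i-x_l)|$ over the simplex is at most $M^n(n!)^{-3/4}$, after enlarging $M$.

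So the $n$th term of \eqref{eq:W} has norm at most $M^n(n!)^{-1/4}$, where $M$ now depends on $\rho$ and on bounds for $|z|$ and $|s|$. This proves convergence and analyticity. Translation invariance follows from the cyclicity of the trace.

\subsection{Commutation with the first Hamiltonian}
Let $\mathcal X_n$ be the space of step functions $\ell:\R/2\pi\Z\to\{\pm1\}$ with $2n$ jumps $x_1,\dots,x_{2n}$, equipped with Lebesgue measure in the $x_i$. Put $\eta_i=1$ if $\ell$ decreases at $x_i$ and $\eta_i=-1$ otherwise. These signs alternate around the circle. Define $\mathcal E(\ell):=\sum_{i<l}\eta_i\eta_lC(x_i-x_l)$ and
\begin{equation}\label{eq:WP}
\begin{split}
W_P(z;u,s)&:=2\cosh2\pi P+\sum_{n\ge1}(-z)^n\int_{\mathcal X_n}\exp\Bigl(P\int_0^{2\pi}\!\ell\,dx+\sum_i\eta_i\phi(x_i)+s\,\mathcal E(\ell)\Bigr),\\
T_P(z;b)&:=\Op_1W_P(z;bu,b^2).
\end{split}
\end{equation}
This is the transfer matrix of \cite{BLZ1} in normally ordered form; the parameters used there are $\beta^2=-b^2/2$, $p=iP$ and $\lambda^2=-z$.

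\begin{lemma}\label{lem:energy}
On $\mathcal X_n$ we have $\mathcal E\le n\log2$. Moreover $\mathcal E\le\log d+M_n$, where $d$ is the least distance between two jumps and $M_n$ depends only on $n$.
\end{lemma}

\begin{proof}
The kernel $C+\log2$ is nonnegative and decreases with the distance. Replacing $C$ by it changes $\mathcal E$ to $\mathcal E-n\log2$, since $\sum_{i<l}\eta_i\eta_l=-n$. With this kernel, the interactions of $x_i$ with the jumps on either half circle starting at $x_i$ form an alternating sum. Its terms decrease in size and the first is nonpositive, so the sum is nonpositive. This gives the first bound.

Two closest jumps are neighbours and have opposite signs. Their mutual interaction is $\log d+O(1)$. Their total interaction with any other jump is bounded, because its distances to the two differ by a factor of at most $2$. The remaining jumps still alternate, so the first bound applies to them.
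\end{proof}

The volume of $\mathcal X_n$ is $2(2\pi)^{2n}/(2n)!$, and $\|\exp\sum\eta_i\phi(x_i)\|_\rho\le e^{2n\rho}$. So $W_P$ converges in $\Sy$ for $s\ge0$ and is entire in $z$. It is smooth in $s\geq0$, by Cauchy--Schwarz and because all powers of $C$ are integrable. Small negative powers of $d$ are integrable too, so each coefficient of $z^n$ in $T_P$ is analytic in $b$ near the real axis.

The next statement is known \cite{FF,BLZ3}. We include a proof in our normalization.

\begin{proposition}\label{prop:screen}
For real $b$ and $P$, each coefficient of $z^n$ in $T_P(z;b)$ commutes with
\[
K_P(b):=\Op_1\av{\bigl(\tfrac12+\tfrac34b^2+\tfrac18b^4\bigr)u_x^2+Pb\,u^3+\tfrac18b^2u^4}.
\]
\end{proposition}

\begin{proof}
By analyticity we may assume $b^2>3$. Put $w:=2P/b+u$ and $h(w):=w^4+(b^2+6+4b^{-2})w_x^2$. Then $K_P(b)$ differs from $\frac18b^2\Op_1\av{h(w)}$ by a constant and a multiple of the grading operator $D_0$, and both of these commute with $T_P$.

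Let $\mathsf w$ be the integrand in \eqref{eq:WP}, evaluated at $(bu,b^2)$. As a function of $u$, it is the exponential of an affine form. By Wick's theorem, multiplying $\Op_1(\mathsf w)$ by $\Op_1\av{h(w)}$ on the left, or on the right, gives the symbol $\av{h(w+a_-)}\mathsf w$, or $\av{h(w+a_+)}\mathsf w$, where
\[
a_\pm(x)=\pm ib\sum_i\eta_i\sum_{j>0}e^{\pm ij(x-x_i)} .
\]
Since $\sum\eta_i=0$, both series sum to
\[
a(x)=-\frac b2\sum_i\eta_i\cot\frac{x-x_i}2,
\]
for $\pm\operatorname{Im}x>0$ respectively. It suffices to evaluate symbols on trigonometric polynomials $u$. The symbol of the commutator is then $i\,\mathsf w\sum_l\operatorname{Res}_{x=x_l}h(w+a)$.

Fix $l$, put $\theta:=\eta_lb$, and write $w+a=f(x)-\frac\theta2\cot\frac{x-x_l}2$. The function $f$ is regular at $x_l$ and does not depend on $x_l$. Differentiating \eqref{eq:WP} gives $\pa_{x_l}\log\mathsf w=\theta f(x_l)$. Using $\frac12\cot\frac t2=\frac1t-\frac t{12}+O(t^3)$, we find, with all functions evaluated at $x_l$,
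\begin{align*}
\operatorname{Res}_{x=x_l}h(w+a)&=-4\theta f^3+12\theta^2ff'+\theta^3f+(12\theta+8\theta^{-1})f''\\
&=(\pa_x+\theta f)Z,\qquad\qquad Z:=(12\theta+8\theta^{-1})f'-4f^2+\theta^2 .
\end{align*}
Hence the $l$th term is $i\,\pa_{x_l}(Z(x_l)\mathsf w)$. It is integrable over $\mathcal X_n$, since the residue is $O(d^{-3})$ and $\mathsf w=O(d^{b^2})$ by Lemma~\ref{lem:energy}. Integrate first in $x_l$, between its two neighbours. The function $Z\mathsf w=O(d^{b^2-2})$ vanishes at both ends, so the integral is zero.
\end{proof}

\begin{proposition}\label{prop:K1}
We have $[K_1(\sigma),T(z;\sigma)]=0$.
\end{proposition}

\begin{proof}
Both operators are entire in $\sigma$, so we may work with power series in $\sigma$. Consider \eqref{eq:W} at $(\sigma u,\sigma^2)$, with $A(y)$ replaced by an arbitrary matrix of power series in $y$. The coefficient of $\sigma^m$ in its $n$th term involves only the Taylor coefficients of the matrix up to degree $m$. It is a sum of $O(2^nn^m)$ products, each with at most $m/2$ factors $C$. By Cauchy--Schwarz its norm is $O(M^n/\sqrt{n!})$, where $M$ depends only on $m$, $\rho$ and a bound for those Taylor coefficients. So the coefficient of $\sigma^m$ in the whole series converges absolutely and depends continuously on them. It is unchanged if the matrix is conjugated by a constant matrix.

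For the matrix $\left(\begin{smallmatrix}P&-ze^{-y}\\ e^y&-P\end{smallmatrix}\right)$, summing over the insertions of the diagonal entries gives \eqref{eq:WP}. So the expansion of $T_P(z+P^2;\sigma/P)$ in $\sigma$ comes from this matrix with $(z,y)$ replaced by $(z+P^2,y/P)$. Conjugation by $\left(\begin{smallmatrix}1&-P\\0&1\end{smallmatrix}\right)$ turns it into
\[
\begin{pmatrix}P(1-e^{y/P})&-ze^{-y/P}-4P^2\sinh^2\frac y{2P}\\[2pt] e^{y/P}&P(e^{y/P}-1)\end{pmatrix},
\]
which tends to $A(y)$ coefficientwise as $P\to\infty$. Hence $T_P(z+P^2;\sigma/P)\to T(z;\sigma)$ coefficientwise in $\sigma$. Also $K_P(\sigma/P)\to K_1(\sigma)-\frac1{240}$. Now pass to the limit in Proposition~\ref{prop:screen}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:T}}
We do not know that $K_1$ alone has simple spectrum. Instead we adapt Poincar\'e's argument on first integrals of a nondegenerate Hamiltonian. The nondegeneracy comes from Appendix~\ref{app}: the coefficient of $\sigma^2$ in $E_1(\lambda;\sigma)$ is
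\begin{equation}\label{eq:twist}
E^{(2)}(r)=\sum_{j\ge1}\bigl(-3r_j^2+(6j-3)r_j\bigr),\qquad r=r(\lambda).
\end{equation}

Put $Y:=[T(z;\sigma),K_k(\sigma)]=\sum_m\sigma^mY_m$. Each $Y_m$ has a translation invariant symbol of finite degree, because this holds for the coefficients of $T$ and $K_k$. By Proposition~\ref{prop:K1}, $Y$ commutes with $K_1$. In the basis $\psi_\lambda(\sigma)$ its diagonal entries vanish, since $K_k$ is diagonal. So $(\psi_\mu,Y\psi_\lambda)$ can be nonzero as a function of $\sigma$ only if $\mu\ne\lambda$ and $E_1(\mu;\cdot)=E_1(\lambda;\cdot)$.

Suppose $Y\ne0$, and let $Y_m$ be its first nonzero coefficient. As $\psi_\lambda(0)$ is proportional to $p_\lambda$, we obtain
\begin{equation}\label{eq:res}
(p_\mu,Y_mp_\lambda)\ne0\quad\Longrightarrow\quad\mu\ne\lambda\ \text{ and }\ E^{(2)}(r(\mu))=E^{(2)}(r(\lambda)).
\end{equation}
Choose such a pair, put $\delta:=r(\mu)-r(\lambda)\ne0$, and let $N$ bound the parts of $\lambda$ and $\mu$. For $r\in\Z_{\ge0}^N$, let $y(r)$ be the coefficient of $\prod p_j^{r_j+\delta_j}$ in $Y_m\prod p_j^{r_j}$. Since $Y_m$ has finite degree, $y$ is a polynomial in $r$, and it is nonzero. By \eqref{eq:res}, the product
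\[
y(r)\,\bigl(E^{(2)}(r+\delta)-E^{(2)}(r)\bigr)
\]
vanishes on $\Z_{\ge0}^N$. But the second factor is $-6\sum\delta_jr_j$ plus a constant, which is also a nonzero polynomial. This is a contradiction.

Thus $T$ commutes with all $K_k$. Their joint spectrum on $\Lambda_n$ is simple for small $\sigma$. So $T$ is diagonal in the basis $\psi_\lambda(\sigma)$ for small $\sigma$, and by analyticity for all real $\sigma$. \qed

\section{Applications to quantum KdV hierarchies}\label{sec:appl}

\subsection{Hill's operator and the eigenvectors}
We use the following theorem, proved in \cite{KP} for $k\ge0$ and in \cite{KMT} for $k=-1$, and rescaled here to period $2\pi$.

\begin{theorem}[Birkhoff coordinates]\label{thm:birk}
There is a map $q\mapsto\xi(q)=(\xi_j)_{j\ge1}$ which, for every integer $k\ge-1$, is a real analytic diffeomorphism from $H^k_0$ onto the space of complex sequences with $\sum j^{2k+1}|\xi_j|^2<\infty$. It satisfies $\xi(0)=0$, its differential at $0$ is $(\om_j/\sqrt j)_j$ up to phases, and $|\xi_j|^2=J_j$. The flow of $X_{J_j}$ rotates $\xi_j$ with period $2\pi$ and fixes the other coordinates. The isospectral sets are the level sets of $(J_j)_j$.
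\end{theorem}

This gives (H1) for $F=\Delta$. For (H2), integrate \eqref{eq:J} by parts to get
\begin{equation}\label{eq:contour}
J_j=\pm\frac1{2\pi^2}\oint\frac{z\,\pa_z\Delta}{\sqrt{\Delta^2-4}}\,dz,
\end{equation}
where the contour encloses the two endpoints of $\gamma_j$ and no other zero of $\Delta^2-4$. The right side is an analytic functional of $\Delta$. On a ball of potentials the spectrum is uniformly bounded below. So by Rouch\'e's theorem, on a large enough disc, the same contour encloses the $j$th gap of every potential in the ball whose discriminant is close to the given one.

Finally, second order perturbation theory gives
\begin{equation}\label{eq:Delta2}
\Delta(z;u)=2\cos2\pi\sqrt z+\frac{4\pi\sin2\pi\sqrt z}{\sqrt z}\sum_{j\ge1}\frac{|\om_j|^2}{4z-j^2}+O(\|u\|^3).
\end{equation}
So (H3) holds with $z_j=j^2/4$ and $\kappa_j=(-1)^j4\pi^2/j$. Theorem~\ref{thm:T} gives (H4). The actions determine the torus, so Theorem~\ref{thm:crit} holds along the whole sequence. This proves Theorem~\ref{thm:main}(ii).

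\subsection{The eigenvalues}
Fix $k\ge1$. We need three lemmas.

\begin{lemma}\label{lem:shape}
Up to a constant $\hbar\,a_k(\hbar\sigma^2)$ with $a_k$ a polynomial, $K_k-D_k$ is a finite linear combination, with numerical coefficients, of operators
\[
\sigma^{m-2+2e}\hbar^e\,\Op_\hbar(G),\qquad G=\av{u^{(d_1)}\cdots u^{(d_m)}},
\]
where $m\ge2$, $e\ge0$, $(m,e)\ne(2,0)$ and $\sum d_i\le2k+4-2m-2e$.
\end{lemma}

\begin{proof}
A term $\epsilon^lu^{(d_1)}\cdots u^{(d_m)}$ in the density of $G_k$ comes from integrating $\psi_1^k\lambda_l$ over the genus $g$ Double Ramification cycle with $m+1$ markings, where $\psi_1$ is the cotangent class and $\lambda_l$ the Hodge class \cite[Section~3.1]{vIR1}. Hence $k+l=2g-2+m$ and $e:=g-l\ge0$. The homogeneity of the reduced densities \cite[Section~3.2]{vIR1} gives $\sum d_i+m-l\le k+2$, which is the stated bound. The substitution \eqref{eq:K} produces the factor $\sigma^{m-2+2e}\hbar^e$.

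Terms with $m=1$ have mean zero. By \cite[Appendix~A]{vIR1}, $G_k$ has degree $k$ in $\epsilon$, so constants have $e\ge1$; and the terms with $(m,e)=(2,0)$ add up to $D_k$.
\end{proof}

\begin{lemma}\label{lem:GN}
Let $G$ be as in Lemma~\ref{lem:shape} and $G_N:=G\circ\Pi_N$. There is a constant $M$ such that, for all $\hbar$, all $N\ge0$ and all $R$-bounded $\psi$,
\[
|(\psi,\Op_\hbar(G-G_N)\psi)|\le M(N+1)^{-3/2}\,(\psi,D_k\psi).
\]
Moreover, $G_N\to G$ uniformly on bounded subsets of $H^k_0$.
\end{lemma}

\begin{proof}
Consider the terms with $m'$ creation and $m''=m-m'$ annihilation operators. By translation invariance $m',m''\ge1$, and the indices in the two groups have the same sum $l$. In $G-G_N$ we have $l>N$, and the coefficient is at most $l^d$ in modulus, where $d=\sum d_i$.

Let $\Sigma_{m'}(l)$ be the sum of $\|\psi_a\|^2$ over the $a\in\Z_{>0}^{m'}$ with sum $l$. There are at most $l^{m'-1}$ such $a$. By Cauchy--Schwarz, the terms considered contribute at most a constant times
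\[
\sum_{l>N}l^{\,d+(m-2)/2}\,\Sigma_{m'}(l)^{1/2}\,\Sigma_{m''}(l)^{1/2}.
\]
By Lemma~\ref{lem:shape}, the exponent is at most $2k+3-\frac32m-2e\le2k-\frac32$. By \eqref{eq:ann},
\[
\sum_ll^{2k}\Sigma_{m'}(l)\le (m')^{2k+1}R^{m'-1}(\psi,D_k\psi).
\]
Another application of Cauchy--Schwarz gives the bound. The same estimate for functions gives the last claim.
\end{proof}

\begin{lemma}\label{lem:class}
Let $\sum j^{2k+1}I_j<\infty$. Then $\mathcal H_k(I;\sigma)$ extends smoothly to $\sigma=0$, with value $\sum j^{2k+1}I_j$. For $\sigma\ne0$, its derivative in $\sigma$ is the Haar average of $\pa_\sigma H_k(u;\sigma)$ over $\To_\sigma(I)$.
\end{lemma}

\begin{proof}
Put $H:=H_k(\,\cdot\,;1)$ and write $H=\widetilde H\circ\xi$. By Lemma~\ref{lem:shape}, $H_k(u;\sigma)=\sigma^{-2}H(\sigma u)$. Hence $\mathcal H_k(I;\sigma)=\sigma^{-2}\widetilde H(\sigma\sqrt I)$. Since $\widetilde H(\xi)=\sum j^{2k+1}|\xi_j|^2+O(\|\xi\|^3)$, the first claim follows.

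Differentiating the two scaling formulas reduces the second claim to showing that the Haar average of $dH(q)[q]$ over a torus is $d\widetilde H(\xi)[\xi]$. Split $d\xi(q)[q]=\sum_jv_j$ into its components in the coordinate planes, and view $\xi_j$ as a vector in the $j$th plane. The function $\widetilde H$ depends only on the $|\xi_j|$. So $d\widetilde H[v_j]=0$ if $\xi_j=0$, and otherwise
\[
d\widetilde H[v_j]=d\widetilde H[\xi_j]\,\frac{dJ_j(q)[q]}{2J_j}.
\]
The factor $d\widetilde H[\xi_j]$ is constant on the torus, and the fraction has average $1$ by Lemma~\ref{lem:virial}. The sum over $j$ converges uniformly, because the torus is compact in $H^k_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}{\upshape(i)}]
Let $\hbar\sum\lambda_i^{2k+1}\le R$, so that $\psi=\psi_\lambda(\sigma')$ is $R$-bounded, and let $|\sigma'|\le|\sigma|$. Take $N$ large in Lemma~\ref{lem:GN} and bound $G_N$ by Lemma~\ref{lem:bound}. This gives
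\[
(\psi,D_k\psi)\le2E_k+M,\qquad |\pa_\sigma E_k|=|(\psi,(\pa_\sigma K_k)\psi)|\le M\bigl(1+(\psi,D_k\psi)\bigr),
\]
with $M$ independent of $\hbar$, $\lambda$ and $\sigma'$. Since $E_k(\lambda;0)$ is bounded, Gr\"onwall's inequality shows that $(\psi,D_k\psi)$ and $\pa_\sigma E_k$ are uniformly bounded.

The set $\mathcal K:=\{I\geq 0:\sum j^{2k+1}I_j\le R\}$ is compact and metrizable in the product topology. Suppose that $\hbar\to0$ and $\hbar r(\lambda)\to I$ in $\mathcal K$. For each $\sigma'\ne0$, part (ii) and Lemma~\ref{lem:GN} show that $\pa_\sigma E_k(\lambda;\sigma')$ converges to the Haar average of $\pa_\sigma H_k$ over $\To_{\sigma'}(I)$. By Lemma~\ref{lem:class} and dominated convergence,
\begin{equation}\label{eq:cont}
E_k(\lambda;\sigma)-\hbar\sum_i\lambda_i^{2k+1}\ \longrightarrow\ \mathcal N(I):=\mathcal H_k(I;\sigma)-\sum_jj^{2k+1}I_j .
\end{equation}

Every $I\in\mathcal K$ is such a limit, with $r_j=\lfloor I_j/\hbar\rfloor$. As \eqref{eq:cont} holds along all convergent sequences, a diagonal argument shows that $\mathcal N$ is continuous on $\mathcal K$. Subtracting $\mathcal N(\hbar r(\lambda))$ from \eqref{eq:cont} now gives
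\[
E_k(\lambda;\sigma)-\mathcal H_k(\hbar r(\lambda);\sigma)\to0
\]
along every convergent sequence. Compactness of $\mathcal K$ makes the convergence uniform.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:BLZ}}
We apply Theorem~\ref{thm:crit} to $W_P$ and the $J_j^P$, with $\sigma=1$ and $\hbar=b^2$. At $s=0$, \eqref{eq:WP} is the expansion in $z$ of the trace of the monodromy of $Y'=\left(\begin{smallmatrix}v&-z\\1&-v\end{smallmatrix}\right)Y$. Therefore $F(z;u)=\Delta(z;q)$, with $v$ and $q$ as in \eqref{eq:JP}.

\medskip\noindent\emph{Hypothesis {\upshape(H2)}.}
At $z=0$, Hill's equation has the positive solution $\exp\int v$, with Floquet multiplier $e^{2\pi P}>1$. So the spectrum lies in $z>0$. Formula \eqref{eq:contour}, with the factor $z$ replaced by $\log z$, computes $J_j^P$, and (H2) follows as before.

\medskip\noindent\emph{Hypothesis {\upshape(H1)}.}
We claim that $u\mapsto q-\av q$ is a real analytic diffeomorphism $L^2_0\to H^{-1}_0$. Given $q_0\in H_0^{-1}$, there is exactly one $z_0$ below the spectrum with $\Delta(z_0;q_0)=2\cosh2\pi P$. The logarithmic derivative of the growing Floquet solution at $z_0$ is the unique $v$ of mean $P$ for which $v_x+v^2-q_0$ is constant. So the map is bijective. Its differential is $\frac12(\pa_x+2v)$ modulo constants. This is invertible, because $\pa_x+2v:L^2\to H^{-1}$ is invertible and $(\pa_x+2v)^{-1}1>0$. The claim follows.

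Since $\av q$ and $z_0$ are spectral invariants, the diffeomorphism takes the level sets of $F$ to the isospectral sets. Let $g$ be the gradient of $\Delta(z;q)$ in $q$. It is a combination of products of two solutions of Hill's equation, so $g'''=4(q-z)g'+2q'g$. Hence
\[
dq[X_{F(z)}]=\tfrac14(\pa_x+2v)\,\pa_x\,(2v-\pa_x)g=\tfrac14(-g'''+4qg'+2q'g)=z\,g'=z\,X_{\Delta(z)} .
\]
The factor $z$ cancels the factor $1/z$ in \eqref{eq:JP}, so $X_{J_j^P}$ is mapped to $X_{J_j}$. Now (H1) follows from Theorem~\ref{thm:birk} with $k=-1$.

\medskip\noindent\emph{Hypothesis {\upshape(H3)}.}
Take $z_j=P^2+j^2/4$. To first order, the $j$th Fourier coefficient of $q$ is $(P+ij/2)\om_j$, whose squared modulus is $z_j|\om_j|^2$. The shift $\frac14\av{u^2}$ of the mean of $q$ does not contribute to second order at $z_j$, which is a critical point of $\Delta(\,\cdot\,;P^2)$. So (H3) follows from \eqref{eq:Delta2} and from $J^P_j=J_j(q)/z_j+O(\|u\|^3)$.

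\medskip\noindent\emph{Hypothesis {\upshape(H4)}.}
The coefficients of $T_P(z;b)$ in $z$ commute with each other for $-1<b^2<0$ \cite{BLZ1,BLZ3}, and hence for real $b$ by analyticity. For real $b$ they are Hermitian. Consider the coefficients of $b^{-2}(T_P(z;b)-T_P(z;0))$. They are analytic in $b\in\R$. At $b=0$ they are diagonal in the basis $p_\lambda$, and by (H3) they separate partitions. Rellich's theorem, applied on $\Lambda_n$ to a generic real combination of finitely many of them, gives the required basis, with $b=\sigma\sqrt\hbar$. \qed

\appendix
\section{The first eigenvalue to second order}\label{app}
Take $\hbar=1$, so that $K_1(\sigma)=K_1(0)+\sigma V$ with $V=\Op_1\av{u^3}$. The operator $V$ joins two parts $a,b$ into $a+b$, or performs the reverse cut. A join raises $\sum\lambda_i^3$ by $3ab(a+b)$. So $V$ has no matrix elements inside an eigenspace of $K_1(0)$, and the usual second order formula applies:
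\[
E^{(2)}(r(\lambda))=\sum_\mu\frac{|V_{\mu\lambda}|^2}{E_1(\lambda;0)-E_1(\mu;0)} .
\]
In the normalized monomial basis, the squared matrix elements and the resulting contributions are as follows, with $n=a+b$.
\[
\renewcommand{\arraystretch}{1.4}
\begin{array}{c|c|c|c}
 &\text{join}&\text{cut}&\text{contribution}\\\hline
a<b&36abn\,r_ar_b(r_n+1)&36abn\,(r_a+1)(r_b+1)r_n&12\bigl(r_n(r_a+r_b+1)-r_ar_b\bigr)\\
a=b&18a^3r_a(r_a-1)(r_n+1)&18a^3(r_a+1)(r_a+2)r_n&3\bigl((4r_a+2)r_n-r_a(r_a-1)\bigr)
\end{array}
\]
In the sum, all products $r_ar_b$ with $a\ne b$ cancel, and \eqref{eq:twist} remains. Restoring $\hbar$ and writing $I_j=\hbar r_j$, we get, for fixed $\lambda$ and $\hbar$,
\[
E_1(\lambda;\sigma)=\sum_jj^3I_j-3\sigma^2\sum_jI_j^2+\hbar\Bigl(\frac1{240}+\sigma^2\sum_j(6j-3)I_j\Bigr)+O(\sigma^3).
\]
The first two terms are the beginning of the classical Birkhoff normal form of KdV \cite{KP}, in agreement with Theorem~\ref{thm:main}. The third is a quantum correction.

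\end{document}
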